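\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{{\bf 1}}
\newcommand{\HH}{{\cal H}}
\newcommand{\UU}{{\cal U}}
\newcommand{\XX}{{\cal X}}
\newcommand{\WW}{{\cal W}}
\newcommand{\CC}{{\cal C}}
\newcommand{\cS}{{\cal S}}

\begin{document}
\title{Explicit graphs of every degree and size\\ that stay Ramanujan under reweighting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $d$-regular graph is Ramanujan if all its nontrivial eigenvalues lie in
$[-2\sqrt{d-1},2\sqrt{d-1}]$. For fixed $d\ge3$ and all large $n$ with $nd$
even, we construct in deterministic polynomial time a $d$-regular graph on
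exactly $n$ vertices, split into perfect matchings or into $2$-factors, in
which every union of factors of degree at least $3$ is Ramanujan. More
generally, give the factors in such a union real weights of absolute value in
$[\epsilon,1]$, where $\epsilon>0$ is fixed. Simultaneously for all these
weightings, every nontrivial eigenvalue is smaller in absolute value than the
norm of the corresponding weighted tree, by at least $n^{-0.56}$. The
restriction on the weights cannot be removed. The graph is obtained by
derandomizing a sequence of switchings that are slightly biased against
closing certain cycles of logarithmic length.
\end{abstract}

\section{Introduction}

Call a $d$-regular graph with $n$ vertices an $(n,d,\lambda)$-graph if its
adjacency matrix has norm at most $\lambda$ on $\one^\perp$, the space of
vectors with sum zero. It is (two-sided) {\em Ramanujan} if
$\lambda\le2\sqrt{d-1}$. A construction is {\em explicit} if it is
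deterministic and runs in time polynomial in $n$.

The algebraic constructions of Ramanujan graphs \cite{LPS}, \cite{Ma},
\cite{Mo} need $d-1$ to be a prime power and give special values of $n$.
Bipartite Ramanujan multigraphs of all degrees and sizes were obtained in
\cite{MSS} and made explicit in \cite{Co}. Building on \cite{MOP}, Alon
\cite[Theorem 1.3]{Al} gave explicit $(n,d,2\sqrt{d-1}+\epsilon)$-graphs for
all fixed $d$ and $\epsilon$ and all large $n$ with $nd$ even. The error term
has since been removed. Huang, McKenzie and Yau \cite{HMY} proved that about
$69\%$ of all large $d$-regular graphs are Ramanujan, and a recent preprint
\cite{OAI} constructs such graphs explicitly for all large even $n$. Cohen and
Maor \cite{CM} study how far below $2\sqrt{d-1}$ the second eigenvalue can be.

These results control one matrix for each graph. Graphs that are put together
from several pieces, like the packings of Ramanujan graphs in \cite{Al},
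usually lose the sharp bound. Here we construct pieces for which no
combination loses it.

\begin{theo}
\label{t11}
Fix $d\ge3$ and let $n$ be large. There is an explicit simple $d$-regular
graph on $n$ vertices with a partition of its edges into $d$ perfect matchings
(if $n$ is even), or into $d/2$ two-factors (if $d$ is even), so that every
union of parts of degree $d'\ge3$ is an
$(n,d',2\sqrt{d'-1}-n^{-0.56})$-graph.
\end{theo}

This is the case of weights $0$ and $1$ in our main result. To state it, fix
an involution $c\mapsto\bar c$ of the set of {\em colors} $[d]$. A {\em colored
graph} on $[n]$ is given by permutations $\pi_1,\dots,\pi_d$ with
$\pi_{\bar c}=\pi_c^{-1}$, where $\pi_c$ has no fixed point if $c=\bar c$.
Each {\em class} $\{c,\bar c\}$ thus forms a perfect matching or a $2$-factor.
Let $A_c$ be the matrix of $\pi_c$. For real weights with $a_c=a_{\bar c}$ put
$A(a)=\sum_ca_cA_c$ and
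$$
\lambda_*(a)=\min_{z\ge0}f_a(z),\qquad
f_a(z)=2z+\sum_{c}\left(\sqrt{z^2+a_c^2}-z\right).
$$
By a formula of Akemann and Ostrand \cite{AO}, $\lambda_*(a)$ is the norm of
the infinite tree in which the edges at every vertex have weights
$a_1,\dots,a_d$. It equals $2\sqrt{d'-1}$ if $d'\ge 2$ weights are $1$ and the
rest are $0$. If at most two weights are nonzero, then
$\lambda_*(a)=\sum|a_c|$ bounds $\|A(a)\|$ trivially. Call $a$ an
{\em $\epsilon$-weighting} if at least three of the $a_c$ are nonzero and all
nonzero ones satisfy $\epsilon\le|a_c|\le1$.

\begin{theo}
\label{t12}
Fix $d\ge3$, the involution and $0<\epsilon\le1$. For all large $n$ (even, if
some color has $c=\bar c$) there is an explicit simple colored graph on $n$
vertices such that every $\epsilon$-weighting $a$ satisfies
$$
\big\|A(a)|_{\one^\perp}\big\|\le\lambda_*(a)-n^{-0.56}.
$$
\end{theo}

Some restriction on the weights is necessary.

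\begin{prop}
\label{p13}
If $n$ is not divisible by $8$, then for any three perfect matchings on $[n]$
there is a weighting $a=(1,1,x)$ with $\|A(a)|_{\one^\perp}\|>\lambda_*(a)$.
\end{prop}

The closest earlier results on weighted graphs are those of Bordenave and
Collins \cite{BC}, who proved the bound $\lambda_*(a)+o(1)$ for random
permutations, and of O'Donnell and Wu \cite{OW}, who derandomized it with an
arbitrarily small constant error. Both apply to general polynomials in the
permutations. Mohanty and O'Donnell \cite{MO} obtain exact one-sided bounds
for a wide class of operators, one operator at a time. As far as we know, even
the existence of the graphs in Theorem \ref{t12} is new, with or without the
term $n^{-0.56}$. A random regular graph already fails with probability about
$0.31$ for the all-ones weighting, so a union bound is not available.

The construction applies $O(n\log n)$ switchings to a graph of large girth.
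Near the end the switchings are biased against closing certain cycles in which
every class occurs an even number of times. The product of the weights along
such a cycle is nonnegative for every real weighting, and for this reason one
bias moves both ends of all the spectra inwards. To analyze the process we
follow the resolvent along curves of parameters on which it is almost a
martingale. This is the method of characteristics from random matrix theory,
see \cite{AH}, \cite{SW}. Resolvents of regular graphs were studied through
switchings in \cite{BHY}, \cite{HMY}. We also use a weighted Ihara--Bass
identity as in \cite{WF}, a barrier in the spirit of \cite{BSS}, and
pessimistic estimators \cite{Ra}. No result of these papers is needed in the
proofs.

Section 2 proves Proposition \ref{p13} and describes the switchings. Section 3
contains the spectral analysis and the proof of Theorem \ref{t12}, and Section
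4 lists some open problems.

\section{The construction}

We write $x\lesssim y$ for $x=O(y)$, and $\tO$ hides powers of $\log n$. Put
$$
\gamma=0.001,\qquad\beta=\frac4{dn},\qquad\theta_*=n^{-0.28},\qquad
\delta=n^{-0.2495}.
$$
Three more constants are chosen in this order: a large even $k$, a small
$\zeta>0$, and a large even $k_1$.

\subsection{Weights and lengths}

\noindent{\bf Proof of Proposition \ref{p13}:}\,
The union of the first two matchings is bipartite with sides of equal size.
Let $v\in\one^\perp$ be $1$ on one side and $-1$ on the other. The third
matching has the same number $j$ of edges inside each side, so
$v^TA_3v=8j-n\ne0$. For a suitable sign of $x$ this gives
$|v^TA(a)v|/n\ge2+|x|/n$. On the other hand
$\lambda_*(a)\le f_a(|x|^{2/3})\le2+2|x|^{4/3}$. Take $|x|$ small.
\hfill$\Box$\medskip

For an $\epsilon$-weighting $a$ and $z>0$ define $u_c\in(-1,1)$ by
$u_c/(1-u_c^2)=a_c/(2z)$. Then
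\begin{equation}
\label{e21}
f_a(z)=2z\Big(1+\sum_c\frac{u_c^2}{1-u_c^2}\Big),\qquad
f_a'(z)=2\theta(u),\qquad\mbox{where }\
\theta(u)=1-\sum_c\frac{u_c^2}{1+u_c^2}.
\end{equation}
As $z$ grows, $\theta$ increases from at most $-1/2$ to $1$. Let $u^*(a)$ be
the vector $u$ with $\theta(u)=\theta_*$. Its nonzero coordinates are bounded
away from $0$ and $\pm1$, and the corresponding $z$ satisfies $z=\Theta(1)$
and
\begin{equation}
\label{e22}
f_a(z)=\lambda_*(a)+O(\theta_*^2).
\end{equation}
The {\em targets} are the vectors $u^*(a)$ for $a$ in a $(1/n)$-net of the
$\epsilon$-weightings. We also fix a set $\UU$ of $\tO(1)$ nonnegative
rational vectors $\hat u$, each within $1/n$ of some $|u^*(a)|$ and with the
same support. We choose it so that every target $u^*$ has a $\hat u\in\UU$
with $|u^*_c|=(1+O(1/\log n))\hat u_c$ for all $c$.

A {\em word} $w$ is a sequence of $|w|$ colors in which $c$ is never followed
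by $\bar c$. All walks are nonbacktracking, so the walks from a given vertex
correspond to words. Let $u^w$ be the product of the $u_c$ over the letters of
$w$. Splitting by the first letter gives $\sum_w(u^w)^2=1/\theta(u)$ when
$\theta(u)>0$. For $\hat u\in\UU$ the transfer matrix of this sum is primitive,
with Perron eigenvalue $1-\Theta(\theta_*)$. Hence
\begin{equation}
\label{e23}
\sum_{|w|=m}(\hat u^w)^2=\Theta(1)\qquad\mbox{for }m=O(\log n).
\end{equation}
The {\em length} of $w$ with respect to $\hat u$ is
$\ell_{\hat u}(w)=-\log_n(\hat u^w)^2$. A letter in the support of $\hat u$
has length $\Theta(1/\log n)$. By (\ref{e23}), for bounded $x$ there are
$\tO(n^x)$ words of length at most $x$. A walk or cycle is {\em short} if its
length is at most $0.499$ for some $\hat u\in\UU$.

\subsection{Switchings and cycles}

A {\em half-edge} is a pair $i=(v,c)$, and its partner is
$\bar i=(\pi_c(v),\bar c)$. A {\em switching} takes two half-edges $i,j$ of the
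same color and replaces the edges $g=\{i,\bar i\}$ and $h=\{j,\bar j\}$ by
$\{i,\bar j\}$ and $\{j,\bar i\}$. Put $S=g\cup h$. The switching is
{\em admissible} if no short walk, including the empty one, joins an end of
$g$ to an end of $h$. Given either of $i,j$, at most a fraction $n^{-1/2}$ of
the choices of the other are inadmissible. Primes denote quantities after a
switching.

\begin{lemma}
\label{l21}
A colored graph without short cycles can be found in polynomial time. It is
simple, and admissible switchings create no short cycle in it.
\end{lemma}

\noindent{\bf Proof:}\,
Start from any colored multigraph, counting loops and double edges as cycles.
A short cycle created by an admissible switching must use both new edges, and
must be the merger of a short cycle through $g$ with one through $h$. Give a
short cycle with $m$ edges the weight $(10d)^{-m}$, and let $Y_g<1$ be the
total weight of those through $g$. An admissible switching lowers the total
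weight by at least $Y_g+Y_h-Y_gY_h\ge Y_g$. This is at least $n^{-O(1)}$ if $g$
lies on a short cycle, so polynomially many steps remove all of them.
\hfill$\Box$\medskip

A {\em core} is a connected subgraph of minimum degree at least $2$. Its
{\em rank} is the dimension of its cycle space. A {\em labeling} of a subgraph
assigns a vector $\hat u\in\UU$ to each edge, and a {\em break} is a vertex
at which two different labels meet. The weight of a labeled subgraph is the
product of a factor $\hat u_c^2$ for each edge of color $c$ and label
$\hat u$, and a factor $n^{-\zeta}$ for each break. By (\ref{e23}), the
labeled paths with $O(\log n)$ edges from a given vertex have total weight
$\tO(1)$.

Let $Z_j$ be the total weight of the labeled cores of rank $j$ with at most
$C\log n$ edges, where $C$ is large enough to include every core of length at
most $4001$ for some $\hat u$. For $0\le\xi<1$ put
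$$
\Phi_0=\sum_{j=1}^{4000}n^{\,j-1-\xi j-\zeta j^2}Z_j .
$$

\begin{lemma}
\label{l22}
There is a constant $\xi_0<1$, independent of $\zeta$, so that the following
holds for graphs without short cycles. If $\xi=\xi_0$ then $\Phi_0=o(1)$.
Suppose that $\xi\le\xi_0$ and $\Phi_0\le1$. Apply a random admissible
switching, in which each switching has probability $O(n^{-2})$ and each edge
is removed with probability at least $\beta/2$. Then
$\E\Phi_0'\le(1-\beta/2)\Phi_0+n^{-1-\zeta/2}$.
\end{lemma}

\noindent{\bf Proof:}\,
The girth is $\Omega(\log n)$, so a cycle through a given vertex is determined
by all but its last $\Omega(\log n)$ edges. A core of bounded rank is a cycle
together with $O(1)$ paths. Hence $Z_j\le n^{1-c_1}$ for a constant $c_1>0$,
and we take $\xi_0=1-c_1/4000$.

An old core is destroyed with probability at least $\beta/2$. If a new core of
rank $j$ contains exactly one new edge, delete that edge. What remains is a
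path (if $j=1$), or else consists of $O(1)$ pendant paths attached to one core
of rank $j-1$ or to two cores with ranks adding up to $j$. With $Z_0=n$, these
new cores have expected weight
$\tO(n^{-2})(Z_{j-1}+\sum_{a+b=j}Z_aZ_b)$, where $a,b\ge1$. They contribute
$\tO(n^{-1-\zeta})$ to $\E\Phi'_0$.

If a new core contains both new edges, undo the switching. This gives one old
core of rank $j$, or two with ranks adding up to $j+1$, and changes at most
four breaks. The expected weight of these new cores is
$\tO(n^{4\zeta-2})(Z_j+\sum_{a+b=j+1}Z_aZ_b)$. They contribute
$\tO(n^{\xi_0+5\zeta-2})$. \hfill$\Box$\medskip

The {\em first stage} of the algorithm starts with the graph of Lemma
\ref{l21} and $\xi=\xi_0$. It repeatedly applies the admissible switching that
minimizes $\Phi_0$ and lowers $\xi$ by $\beta/(16000\log n)$, until $\xi=0$.
Each such decrease multiplies $\Phi_0$ by at most $e^{\beta/4}$, and there are
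$O(n\log n)$ steps. The stage therefore ends with $\Phi_0=o(1)$. From now on
$\xi=0$.

\begin{lemma}
\label{l23}
Suppose there is no short cycle and $\Phi_0\le1$. Let $\hat u,\hat v\in\UU$,
let $\ell=\ell_{\hat u}$, and let $x$ be bounded.
\begin{enumerate}
\item[(a)] Two given vertices are joined by $O(1)$ walks with $\ell\le0.999$,
with a constant independent of $\zeta$, and by $\tO(1+n^{x-0.999})$ walks with
$\ell\le x$.
\item[(b)] From a given vertex there are $\tO(1+n^{x-0.999})$ walks with
$\ell\le x$ that end with a nonempty closed subwalk of length at most $0.995$.
\item[(c)] The sum of $(\hat u^w\hat v^{w'})^2$ over all pairs of distinct
walks $w,w'$ with the same ends and $\ell_{\hat u}(w),\ell_{\hat v}(w')\le1$ is
at most $n^{O(\zeta)}$. The pairs with $w'$ empty contribute $\tO(n^\zeta)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:}\,
Consider the walks from $v$ with $\ell\le0.999$ that end at $v'$ or at a
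vertex they have visited before. Form their union one walk at a time. After
the first, every walk that adds an edge raises the rank. If the rank reaches
$4000$, we get a core of rank $4000$ and length at most $4001\cdot0.999<3998$,
contradicting $\Phi_0\le1$. So the union has $O(1)$ vertices of degree above
$2$. A walk of length at most $1$ visits each vertex at most three times.
Therefore all these walks are prefixes of $O(1)$ walks. This proves (a) and
(b) for $x\le0.999$. For larger $x$, first choose a prefix of length
$x-0.999+O(1/\log n)$.

For (c), add the edges of $w$ with label $\hat u$, and then the remaining
edges of $w'$ with label $\hat v$, one at a time. While the rank is at most
$10$ there are $O(1)$ breaks, so the weight is at least $n^{-2-O(\zeta)}$. The
bound on $Z_{10}$ shows that the rank never reaches $10$. Thus the union is a
core with $O(1)$ pendant paths, and it arises from $\tO(1)$ pairs. Now use
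$\sum_jZ_j\lesssim n^\zeta$. If $w'$ is empty there are no breaks.
\hfill$\Box$

\subsection{The bias}

For each $\hat u\in\UU$ fix a color $c$ in its support. List the pairs $(c,w)$
such that $\ell_{\hat u}(w)\le0.9$, the word $w$ neither starts nor ends with
$c$, and every class occurs an even number of times in $w$ and $c$ together.
Let $\WW$ be the concatenation of these lists, so $|\WW|=\tO(n^{0.9})$. Put
$$
\varphi(u)=\tfrac12n^{-1-2\gamma}\sum_{(c,w)\in\WW}u_cu^w .
$$
This is a polynomial in the $u_c^2$, of degree $O(\log n)$, with nonnegative
coefficients. For every target,
\begin{equation}
\label{e24}
n^{-0.552}\lesssim\varphi(u^*)\le\tO(n^{-0.552}).
\end{equation}
The upper bound follows from Cauchy--Schwarz and (\ref{e23}). For the lower
bound take $\hat u$ close to $|u^*|$. By (\ref{e23}), the minimal words of
length above $0.9-C/\log n$ have $\sum(\hat u^w)^2\gtrsim1$, and so
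$\sum\hat u^w\gtrsim n^{0.45}$. The conditions on parities and on the ends can
be met by adding $O(1)$ letters. Indeed, with at least three colors any two
letters can be joined through a word of the form $c'c''c'c''$.

The {\em second stage} runs from time $0$ to a time $t_1=\Theta(1)$ fixed in
Section 3, and each switching takes time $\beta$. The step ending at time $t$
is {\em biased} if $1\le(t_1-t)\log n\le2$. Let $K_c(v,v')$ be the number of
$(c,w)\in\WW$ for which $w$ leads from $v$ to $v'$. This matrix has constant
row and column sums, and entries $\tO(1)$ by Lemma \ref{l23}(a). Let
$K_c^\circ$ be $K_c$ minus its average entry.

We compare the choice of the algorithm with the following {\em random step}.
Choose a color $c$ and half-edges $i,j$ of that color uniformly. In a biased
step multiply the probabilities by $1-n^{-2\gamma}K^\circ_c(v,v')$, where $v$
and $v'$ are the vertices of $i$ and $\bar j$. Finally, condition on
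admissibility. On admissible switchings the density is $1+O(n^{-\gamma})$, and
each edge is removed with probability $(1+O(n^{-1/2}))\beta$. We will often
use the following fact. If $Y$ is a random matrix supported on $S\times S$,
then
\begin{equation}
\label{e25}
\E(\|Y\|\mid g)\le y\ \mbox{ and }\ \E(\|Y\|\mid h)\le y
\quad\mbox{imply}\quad\|\E Y\|\lesssim\beta y .
\end{equation}
This holds because $|v^TYv'|\le\|Y\|(|v_S|^2+|v'_S|^2)$.

Given $u$, consider only the half-edges with color in its support. Let $\HH$
be the space of vectors on them that sum to zero on every color. Let $\Pi$ be
the matrix of $i\mapsto\bar i$, and let $\Pi_u$ be $\Pi$ with the entries of
color $c$ multiplied by $u_c$. A switching adds to $\Pi_u$ the matrix
$$
T=-u_c\big[(e_i-e_j)(e_{\bar i}-e_{\bar j})^T+
(e_{\bar i}-e_{\bar j})(e_i-e_j)^T\big],
$$
which vanishes on $\HH^\perp$. For a uniform switching $\E T=-\beta\Pi_u$ on
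$\HH$. To keep this approximately true under the bias we must bound
$\|K_c^\circ\|$.

The {\em type} $\tau$ of a word records how often each class occurs in it. Let
$P_\tau(i,j)$ count the walks of type $\tau$ from the vertex of $i$ to that of
$j$ that do not start through $i$ and do not end through $j$. The empty walk
counts only if $i\ne j$. The formal series $P=\sum_\tau u^\tau P_\tau$ equals
$(P_0^{-1}-\Pi_u)^{-1}$. For an admissible switching all terms of $P_{SS}$
have length at least $0.499-O(1/\log n)$. Therefore
\begin{equation}
\label{e26}
P'-P=P\,(T+TP_{SS}T)\,P\qquad\mbox{on all types of length at most }0.99 .
\end{equation}
For $\hat u\in\UU$ and $\ell_{\hat u}(\tau)\le0.99$, let $X_\tau$ be the
restriction of $(e^{t-t_1}\hat u)^\tau P_\tau$ to $\HH$. With
$\chi(t)=\min\{\log n,1/(t_1-t)\}$ and a large constant $C$ put
$$
\Phi_1=n^{-2}\exp\Big(C\int_t^{t_1}\chi\Big)\sum_{\hat u,\tau}\tr X_\tau^k .
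$$
The exponential factor is $\tO(1)$. We will have $e^{t_1}\ge d$, so
$\Phi_1=o(1)$ at time $0$.

\begin{lemma}
\label{l24}
If $\Phi_0,\Phi_1\le1$ before a random step, then
$\|\E T+\beta\Pi_u\|\lesssim\beta n^{-1/2}$ on $\HH$ for every bounded $u$, and
the expected increase of $\Phi_1$ is $\tO(n^{-2})$.
\end{lemma}

\noindent{\bf Proof:}\,
The matrix $K_c$ is a sum of $\tO(1)$ blocks of matrices $P_\tau$ of length at
most $0.9$. So in a biased step $\|K_c^\circ\|=\tO(n^{0.45+2/k})$, and the bias
changes $\E T$ by $O(n^{-2}\max_c\|K_c^\circ\|)$. By (\ref{e25}) the
conditioning changes it by $O(\beta n^{-1/2})$. This proves the first claim.

For symmetric matrices,
\begin{equation}
\label{e27}
\tr(X+\Delta)^k\le\tr X^k+k\tr X^{k-1}\Delta+
O\big(\tr X^{k-2}\Delta^2+\|\Delta\|_F^k\big).
\end{equation}
To see this define $y$ by $\tr X^{k-2}\Delta^2=y^{k-2}\|\Delta\|_F^2$. By
H\"older's inequality, $\||X|^a\Delta|X|^b\|_F\le y^{a+b}\|\Delta\|_F$ when
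$2a+2b\le k-2$. Splitting each power of $X$ in half, a term with $m\ge2$
factors $\Delta$ is at most $y^{k-m}\|\Delta\|_F^m$.

Apply (\ref{e27}) to the change $\Delta_\tau$ of $X_\tau$ given by
(\ref{e26}). By Lemma \ref{l23}(a), $\|\Delta_\tau\|_F=\tO(1)$ and the relevant
terms of $P_{SS}$ are $O(\delta)$. The first claim and (\ref{e25}) give
$\E\Delta_\tau=-\beta|\tau|X_\tau+\tO(\beta\delta n^{4/k})$. The main term
cancels, up to $\tO(\beta^2)X_\tau$, the change of $X_\tau$ caused by advancing
$t$.

Let $\mu(\tau)$ be $(e^{t-t_1}\hat u)^{2\tau}$ times the number of words of
type $\tau$, so that $\sum_\tau\mu(\tau)\lesssim\chi$. Lemma \ref{l23}(a) gives
$\|\sum_\tau y_\tau X_\tau e_i\|^2\lesssim\sum_\tau y_\tau^2\mu(\tau)$ for all
reals $y_\tau$. Hence
$$
\E\Delta_\tau^2\preceq O(\beta)\sum\mu(\tau_2)X_{\tau_1}^2+
\tO(\beta\delta^2)\sum_{\tau_1}X_{\tau_1}^2 ,
$$
where the first sum is over the ways to write $\tau$ as $\tau_1+\tau_2$ plus
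one letter. As $\tr X^{k-2}Y^2\le\tr X^k+\tr Y^k$, the expected increase of
$\sum_\tau\tr X_\tau^k$ is $O(\beta\chi)\sum_\tau\tr X_\tau^k+\tO(1)$. The
exponential factor in $\Phi_1$ absorbs the first term. \hfill$\Box$

\section{The spectral analysis}

Fix a target $u^*$ and a vector $\hat u\in\UU$ close to $|u^*|$. Lengths refer
to $\hat u$, and only the $q+1\ge3$ colors in its support are used. The letter
$e$ denotes a class. We write $\partial_e=u_e\,\partial/\partial u_e$, with
the parameter $s$ below held fixed, and $\partial=\sum_e\partial_e$.

\subsection{Resolvents and potentials}

Let $J$ be the incidence matrix of vertices and half-edges. For a small real
$s$ put $M=(I+\Pi_u)^{-1}$, $V=MJ^T$ and
$$
L=\frac{J^TJ}{q+s}-I-\Pi_u,\qquad
H=JMJ^T-q-s=1+\sum_c\frac{u_c^2}{1-u_c^2}-s-\sum_c\frac{u_c}{1-u_c^2}A_c .
$$
We regard $L$ as an operator on $\HH$ and $H$ as one on $\one^\perp$. Since
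$M\succ0$, they have the same number of positive eigenvalues. Our aim is to
end with $H\succ0$ at $u=u^*$ for some $s$ much larger than $\theta_*^2$.

Let $W=L^{-1}$ and $R=H^{-1}$, both extended by zero, and put
$\omega_e=(1-u_e^2)/(1+u_e^2)$ and $\theta=\theta(u)$. Direct computation
gives, on $\HH$ and on $\one^\perp$,
\begin{gather}
\label{e31}
W=-M+VRV^T,\qquad JW=(q+s)RV^T,\qquad JWJ^T=(q+s)+(q+s)^2R,\\
\label{e32}
\partial H=-V^T\Pi_uV,\qquad\sum_e\omega_e\partial_eH=H-(\theta-s).
\end{gather}
Since $P_0^{-1}=J^TJ/q-I$, the formal expansion of $L^{-1}$ at $s=0$ is $P$.
Write $[\,\cdot\,]$ for the part of a series of length at most $0.99$, and
define
$$
N=[P],\qquad F=W-N,\qquad
\kappa_e=-\tfrac1n\,\partial_e\log|\det L|=\tfrac1n\tr(W\partial_e\Pi_u).
$$

\paragraph{The parameters.}
Let $\CC$ be the cone of vectors $y=(y_e)$ with $\min y\ge c_0\max y\ge0$. The
rational constant $c_0>0$ is so small that $\omega$ lies uniformly in the
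interior of $\CC$ whenever $|u_e|\le|u_e^*|$ for all $e$. At time $t$ we
consider the domain
$$
D_t=\Big\{u:\ u_e=u^*_e\exp(-y_e),\quad y\in\tfrac{t_1-t}2\one+\CC\Big\}.
$$
Call $u$ {\em deep} if $\min y>y_0$, where the integer $y_0$ is large enough
that deep points have $|u_c|\le\hat u_c^4/(10d)$. Let $t_1$ be a multiple of
$\beta$ in $[2y_0+1,2y_0+2]$, so that all of $D_0$ is deep. At points that are
not deep, $\theta=\Theta(\theta_*+|y|)$. The {\em grid points} are the points
of $D_t$ that are not deep and have all $y_e\in(\beta/2)\mathbb Z$. Over all
targets there are at most $n^{3d}$ of them. Call a quantity {\em negligible}
if it is $O(n^{-3d-3})$.

Put $\Lambda_0=0$ and $\Lambda_t(u)=\Lambda_{t-\beta}(e^{-\beta}u)$, adding
$\beta\varphi(u)$ if the step is biased. At time $t$ we always take
$$
s=s_t(u)=\sum_e\omega_e\partial_e\Lambda_t(u).
$$
By (\ref{e24}), $\Lambda_t$, $s_t$ and their derivatives of bounded order are
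$O(n^{-0.55})$ on $D_t$, and
\begin{equation}
\label{e33}
s_{t_1}(u^*)\gtrsim n^{-0.552}/\log n .
\end{equation}

\paragraph{The potentials.}
For each edge, of color $c$, take $1000$ equally spaced vectors of norm
$(1+u_c^{*2})^{1/2}$ in the plane spanned by its two half-edges. Let $\XX$ be
the set of all these vectors. For $x,y\in\XX$ write $Y_{xy}=x^TYy$ and
$\|Y\|_k^k=\sum_{x,y\in\XX}Y_{xy}^k$. Put $p=2+\zeta$, $\alpha=(3d+5)/k$ and
\begin{gather*}
\Psi=n^{-0.485}\theta^{-0.7},\qquad\psi=n^{-0.49}\theta^{-1/2},\qquad
\eta=n^{2\alpha}\Psi/\theta,\\
U=n^{\zeta/1000}\big(n^{1.8\zeta}\theta^{-0.7}+\theta^{-1}(n\theta)^{-\zeta/2}\big),
\qquad
\nu=\min\big\{\theta^{-1},\ n^{3\zeta}\theta^{-0.7}+n^{-\zeta/200}\theta^{-1}\big\}.
\end{gather*}
Since $\theta\ge\theta_*$, we have $\Psi\le n^{-0.009}\theta$,
$\Psi\le n^{-0.289}$ and $\eta\le n^{-0.008}$. Each grid point carries four
potentials:
\begin{align*}
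\Phi_2&=n^{-3d-5}\,\theta^{2k}\tr R^k, &
\Phi_3&=\sum_{x\in\XX}\big(\|Wx\|_p^p/U\big)^{k_1},\\
\Phi_4&=\exp\Big(C_1\int_{\theta_*}^\theta\nu\Big)\,\Psi^{-k}\|F\|_k^k, &
\Phi_5&=\frac\theta{\theta_*}\sum_e\big(n^{0.575}(\kappa_e+\partial_e\Lambda_t)\big)^k .
\end{align*}
The constant $C_1$ will depend on $k$ but not on $\zeta$. As
$\int_{\theta_*}^1\nu=O(\zeta\log n)$, we can choose $\zeta$ so that the
exponential factor in $\Phi_4$ is at most $n$. Let $\Phi$ be $\Phi_0+\Phi_1$
plus the sum of $\Phi_2,\dots,\Phi_5$ over all targets and grid points. A
graph is {\em good at time $t$} if it has no short cycle, $H\succ0$ at all
grid points, and $\Phi\le1$.

At a deep point the series $P$ converges geometrically and $s=\tO(1/n)$. So if
there is no short cycle, then $H\succeq1/2$, $\|W\|\lesssim1$, the entries of
$F$ are $O(n^{-0.495})$, and $\kappa_e,\partial_e\Lambda_t=O(n^{-0.9})$. All
four potentials are therefore negligible at deep points.

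\subsection{Properties of good graphs}

Suppose the graph is good at time $t-\beta$. We study the same graph with the
parameters of time $t$. Every point of $D_t$ is within $O(\beta)$ of a grid
point or a deep point of $D_{t-\beta}$. At that point $\Phi\le1$ gives
$\|R\|\lesssim n^\alpha\theta^{-2}\le n^{0.57}$, and by (\ref{e31}) the entries
of $R$ are $O(1)$. A change of $O(\beta)$ in $H$ thus changes $R$ by a factor
$1+O(\beta n^\alpha\theta^{-2})$ as a quadratic form. It changes the entries
of $W$ by $O(\beta n^\alpha\theta^{-2})=O(\Psi)$. Hence throughout $D_t$,
\begin{equation}
\label{e34}
H\succ0,\qquad\|R\|,\|W\|\lesssim n^\alpha\theta^{-2},\qquad
\max_{i,j}|F_{ij}|\lesssim\Psi .
\end{equation}

Let $N^+$ be $N$ evaluated at $|u|$, and put $\sigma_g=\|N^+_{gg}\|$ for each
edge $g$. Lemma \ref{l23}(a),(c) and the absence of short cycles give
\begin{equation}
\label{e35}
\sum_j(N^+_{ij})^2\lesssim\min\{\log n,\theta^{-1}\},\qquad
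\sum_j(N^+_{ij})^3\lesssim1,\qquad\sigma_g\lesssim\delta,\qquad
\|\sigma\|_2\le n^\zeta .
\end{equation}
Let $Q$ be the diagonal matrix with entry $u_c^2/(1+u_c^2)$ on color $c$, and
put $B=\sum_cu_c^2/(1+u_c^2)^2$. Note that $\partial\theta=-2B$.

\begin{lemma}
\label{l31}
The following hold at all points of $D_t$ that are not deep.
\begin{enumerate}
\item[(a)] $\pm\partial_eH\preceq O(n^\alpha/\theta)H$, and
$\partial H\preceq-\Omega(\theta)+O(1/\theta)H$.
\item[(b)] The entries of $\partial_eF$ are $O(\eta)$.
\item[(c)] There is $\rho=1.01B/\theta+O(1)$ such that
$\sum_{x\in\XX}(x^TWQ^{1/2}v)^k\le\rho^{k/2}\|v\|^k$ for all $v$. In particular
$\|Q^{1/2}Wx\|^2\le\rho$, and the rows of $W$ and $R$ have squared norm
$O(1/\theta)$.
\item[(d)] $\|Wx\|_p^p\lesssim U$ for $x\in\XX$, and
$|\kappa_e+\partial_e\Lambda_t|\lesssim n^{-0.575}$.
\item[(e)] The averages of $W_{ii}$ and of $W_{i\bar i}$ over the half-edges
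of any one color are $O(n^{-0.006}\Psi)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:}\,
(a) Let $y\in\CC$ be bounded and $0<x\le1$. The point with coordinates
$u_e\exp(-xy_e)$ lies in $D_t$, so $H\succ0$ there. By Taylor's formula,
$$
\sum_ey_e\partial_eH\preceq H/x+O(x+n^{-0.55}).
$$
Take $x=\theta$, let $y$ be $\omega$ plus or minus a small multiple of a unit
vector, and subtract the second identity in (\ref{e32}). Since
$\theta^2\preceq O(n^\alpha)H$, this gives the first claim, at all points of
$D_t$. For the second, write $\one=\omega/2+y$ with $y\in\CC$, use
(\ref{e32}) again, and let $x$ be a small multiple of $\theta$.

(b) First let $s=s_t(u)$ vary with $u$. By (a), (\ref{e34}) and
$R_{vv}\lesssim1$, the derivatives of order $j$ of the entries of $R$, and
hence of $F$, are $O((n^\alpha/\theta)^j)$. A function on an interval of length
$x$ satisfies $\max|f'|\lesssim\max|f|/x+x^{j-1}\max|f^{(j)}|$, by polynomial
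interpolation. Use this in directions from $\CC$, with $x=n^{-2\alpha}\theta$
and $j$ large. It shows that the total first derivatives of $F$ are $O(\eta)$.
So those of $R$ are $O(1)$. They equal $\partial_eR+O(n^{-0.55})R^2$, and
(\ref{e32}) gives
\begin{equation}
\label{e36}
(\theta-s)R^2=R+\sum_e\omega_e\partial_eR .
\end{equation}
It follows that the entries of $R^2$ are $O(1/\theta)$. Holding $s$ fixed thus
changes the derivatives by only $O(n^{-0.55}/\theta)=O(\eta)$.

(c) By (\ref{e31}) and (b), $R_{vv'}$ and $\partial_eR_{vv'}$ agree up to
$O(\eta)$ with $\sum u^w$ and $\partial_e\sum u^w$, where the sum is over the
walks from $v$ to $v'$ of length at most $0.99$. On the two ends of an edge of
color $c$, the right side of (\ref{e36}) is therefore
$(I+u_c\Pi)^2/(1+u_c^2)+o(1)$. Also
$$
V^TQV=B+\sum_e\frac{2u_e^2}{(1+u_e^2)^2}\,\partial_eH .
$$
Substituting in (\ref{e31}), and using $u=u^*+O(\theta)$, we get
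$x^TWQWx=(1+o(1))B/\theta+O(1)$ for $x\in\XX$.

In the same way $|x^TWQWy|\lesssim(\widetilde N_{xy}+\eta)/\theta$, where
$\widetilde N_{xy}$ is the sum of $(1+|w|)|u^w|$ over the walks of length at
most $0.99$ between the two edges. The rows of $\widetilde N+\eta$ are bounded
in $\ell^{150}$. By Young's inequality the Gram matrix $(x^TWQWy)$ has norm
$O(1/\theta)$ from $\ell^{300/299}$ to $\ell^{300}$. So $WQ^{1/2}$ has norm
$O(\theta^{-1/2})$ from $\ell^2$ to $\ell^{300}(\XX)$, with a constant
independent of $k$. Interpolating with the bound into $\ell^\infty(\XX)$ given
by the diagonal entries proves (c) for large $k$.

(d) Both bounds hold at the nearby grid point or deep point of time $t-\beta$.
By (c) and the resolvent identity, moving from that point changes $Wx$ by
$o(1)$ in norm, and changes $\kappa_e+\partial_e\Lambda$ by $O(\beta/\theta)$.

(e) Up to a factor depending only on $s$, $\det L=\det(I+\Pi_u)\det H$. With
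$m=\tr R/n$, (\ref{e32}) gives
$$
(\theta-s)(m-1)=s+\sum_e\omega_e\kappa_e+O(1/n)=O(n^{-0.575}),
$$
by (d) and the choice of $s$. The average of $W_{i\bar i}$ is
$O(|\kappa_e|)=O(n^{-0.55})$. If $v$ is the vertex of $i$, then (\ref{e31})
gives $R_{vv}-1=W_{ii}+2u_cW_{i\bar i}+u_c^2W_{\bar i\bar i}+O(1/n)$. Average
this over the colors $c$ and $\bar c$, and note that
$n^{-0.575}/\theta\le n^{-0.006}\Psi$. \hfill$\Box$

\subsection{One switching}

Fix a grid point $u$ of time $t$ and apply a random step. Admissibility,
(\ref{e34}) and (\ref{e35}) give
\begin{equation}
\label{e37}
\|W_{SS}\|\lesssim\delta,\qquad\E\|W_{SS}\|^2\lesssim\Psi^2 .
\end{equation}
So $L-xT$ is invertible for $0\le x\le1$. The number of its positive
eigenvalues does not change, and {\em $H'\succ0$ after every admissible
switching}. With $\Theta=(I-TW_{SS})^{-1}T$ we have, using (\ref{e31}),
\begin{equation}
\label{e38}
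W'=W+W\Theta W,\qquad R'=R+RV^T\Theta VR,\qquad\Theta=T+TW_{SS}T+O(\delta^2).
\end{equation}
For a matrix $Y$, let $\cS(Y)$ be the block diagonal matrix with the block
$\Pi_uY_{gg}\Pi_u$ on each edge $g$.

\begin{lemma}
\label{l32}
On $\HH$,
$\ \|\E\Theta+\beta\Pi_u-\beta\cS(W)\|\lesssim\beta n^{-\gamma}\Psi$.
\end{lemma}

\noindent{\bf Proof:}\,
Lemma \ref{l24} handles $T$, and (\ref{e25}) handles the term $O(\delta^2)$.
The four $2\times2$ blocks of $TW_{SS}T$ are
$\pm u_c^2\Pi(W_{gg}+W_{hh}-W_{gh}-W_{hg})\Pi$, with a plus sign on the
diagonal. The terms $W_{gg}$ in block $(g,g)$ and $W_{hh}$ in block $(h,h)$
give $\beta\cS(W)+O(\beta n^{-1/2})$. Given either edge, the mean of
$\|W_{gh}\|$ is $O((n\theta)^{-1/2})$, so (\ref{e25}) applies to these terms.

By symmetry it remains to consider $W_{hh}=N_{hh}+F_{hh}$ in the blocks other
than $(h,h)$. By (\ref{e35}) and Cauchy--Schwarz, $N_{hh}$ contributes
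$O(\beta n^{\zeta-1/2})$, even if absolute values are taken. For $F_{hh}$ we
may pass to the uniform distribution at a cost $O(\beta n^{-\gamma}\Psi)$. Then
the off-diagonal blocks vanish on $\HH$ after averaging over $i$. The block
$(g,g)$ is bounded by averaging over $j$ and using Lemma \ref{l31}(e) and
(\ref{e35}). \hfill$\Box$\medskip

The {\em predecessor} of $u$ is $e^{-\beta/2}u$ when we consider $\Phi_2$, and
$e^{-\beta}u$ when we consider $\Phi_3,\Phi_4,\Phi_5$. It is a grid point or a
deep point of $D_{t-\beta}$. A superscript $-$ refers to the old graph at the
predecessor, at time $t-\beta$. For the predecessor $e^{-\beta}u$ put
$r=(\theta^--\theta)/\theta$. Then
\begin{equation}
\label{e39}
r=\Theta(\beta/\theta),\qquad\beta\rho\le0.51r+O(\beta),
\end{equation}
and with $D=L^--L=\beta\Pi_u+O(\beta n^{-0.55})$ we have
\begin{equation}
\label{e310}
W-W^-=WDW-WDW^-DW .
\end{equation}
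Thus the change of parameters cancels the main term of $\E\Theta$.

We now show that $\E\Phi_j'\le\Phi_j^-$ up to a negligible error, for
$j=2,3,4,5$. Each $\Phi_j$ is a scalar factor times a convex function $f$ of
some matrix or number $Y$. By convexity, $f(Y')-f(Y^-)$ is at most
$\nabla f(Y)\cdot(Y'-Y^-)$ plus the first-order Taylor remainder of $f$ at $Y$
with increment $Y'-Y$. We call these the {\em linear term} and the
{\em remainder}.

\begin{lemma}
\label{l33}
$\E\Phi_2'\le\Phi_2^-$ up to a negligible error.
\end{lemma}

\noindent{\bf Proof:}\,
Here $H-H^-=\frac\beta2\partial H+O(\beta n^{-0.55})$, and convexity gives
$\tr R^k-\tr(R^-)^k\le-k\tr R^{k+1}(H-H^-)$. For $\Delta=R'-R$, Lemma
\ref{l31}(c) gives $\|\Delta\|_F\lesssim1/\theta$ and
$\E\Delta^2\preceq O(\beta/\theta)R^2$. By (\ref{e27}), (\ref{e32}) and Lemma
\ref{l32}, $\E\tr R'^k-\tr(R^-)^k$ is at most
$$
\frac{k\beta}2\tr R^{k+1}\partial H+
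O\Big(\beta\Psi\tr R^{k+1}+\beta\sum_g\sigma_gd_g+
\frac\beta\theta\tr R^k+\theta^{-k}\Big),
$$
where $d_g=\tr(VR^{k+1}V^T)_{gg}$. We have $d_g\lesssim\|R\|^{k-1}/\theta$ and
$\sum d_g\lesssim\tr R^{k+1}$. So
$\sum\sigma_gd_g\lesssim n^\zeta(\tr R^{k-1}\tr R^{k+1}/\theta)^{1/2}$. By Lemma
\ref{l31}(a) and $\Psi=o(\theta)$, the whole expression is at most
$$
-\Omega(\beta\theta)\tr R^{k+1}+O(\beta/\theta)\tr R^k+
O(\beta n^{2\zeta}\theta^{-2})\tr R^{k-1}+O(\theta^{-k}).
$$
Only eigenvalues of $R$ of size $O(n^\zeta\theta^{-2})$ contribute positively.
The increase is therefore $O(n^{\zeta k}\theta^{-2k-1})=O(n\theta^{-2k})$.
Finally, $\theta\le\theta^-$. \hfill$\Box$\medskip

In the next two lemmas put $b_x=\sum_{i\in S}(|(Wx)_i|+(N^+|x|)_i)$ for
$x\in\XX$.

\begin{lemma}
\label{l34}
$\E\Phi_3'\le\Phi_3^-$ up to a negligible error.
\end{lemma}

\noindent{\bf Proof:}\,
If $\theta\ge n^{-6\zeta}$, then (\ref{e38}) gives
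$\|W'x\|_p^p\lesssim1/\theta\le n^{-\zeta/1000}U$, and $\Phi_3'$ is negligible.
Assume $\theta<n^{-6\zeta}$, so that $\beta\lesssim n^{-6\zeta}r$. Put $v=Wx$,
$Y_x=\|v\|_p^p$, $\Delta=W\Theta v$ and $\tilde v_i=|v_i|^\zeta v_i$. Then
$\|\tilde v\|^2\lesssim1/\theta$ and
$$
Y_x'-Y_x\le p\langle\tilde v,\Delta\rangle+
\binom p2\Big(\sum_i|v_i|^\zeta\Delta_i^2+\|\Delta\|_p^p\Big).
$$
By (\ref{e35}), $\|W\cS(N)v\|\lesssim n^\zeta/\theta$. So Lemma \ref{l32} and
(\ref{e310}) give
$$
|\langle\tilde v,\E(W'-W^-)x\rangle|\lesssim
\beta\theta^{-2}\big(n^{\alpha-0.009}+n^\zeta\theta^{1/2}+n^{2\alpha-1}\theta^{-3}\big)
\lesssim n^{-\zeta}rU .
$$
Also $\E\|\Delta\|_p^p\lesssim U\,\E b_x^p\lesssim
\beta(\log n+\Psi^\zeta/\theta)U\lesssim n^{-\zeta/4}rU$.

For the quadratic term let $v_g$ be the restriction of $v$ to the edge $g$.
Separating the diagonal blocks of $T$ from the rest of $\Theta$, we get
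$$
\E\sum_i|v_i|^\zeta\Delta_i^2\le
1.01\beta\sum_g\sum_i|v_i|^\zeta(W\Pi_uv_g)_i^2+
O\Big(\beta^2\theta^{-2}\sum_i|v_i|^\zeta+\beta\delta^2\theta^{-2}\Big).
$$
Since $\sum_i|v_i|^\zeta\lesssim n(n\theta)^{-\zeta/2}$, the error is
$O(n^{-\zeta/1000}rU)$. By H\"older's inequality the main term is at most
$$
1.02\,\beta\,Y_x^{\zeta/p}\sum_g\|Q^{1/2}v_g\|^2\max_{x'\in\XX\text{ on }g}Y_{x'}^{2/p}.
$$
As a kernel in $(x,g)$, $\|Q^{1/2}v_g\|^2$ has row sums at most $\rho$ and
column sums $O(\rho)$. Multiply by $\binom p2k_1Y_x^{k_1-1}$ and sum over $x$.
By H\"older's inequality and (\ref{e39}) the result is at most
$0.55k_1r\sum Y_x^{k_1}$, as the constant in the column sums enters only to
the power $2/(pk_1)$.

It remains to bound the terms $Y_x^{k_1-m}|Y'_x-Y_x|^m$ with $m\ge2$. If
$b_x\le C\Psi$, then
$|Y_x'-Y_x|\lesssim b_x\sum_{i\in S}|(W\tilde v)_i|+b_x^2/\theta\lesssim1$. The
second moment on this event is
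$O(\beta\Psi^2n^{2\alpha}\theta^{-5})=O(n^{-0.01}rU^2)$. If $b_x>C\Psi$, with
$C$ large, then $b_x\lesssim\sum_{i\in S}(N^+|x|)_i$, and we use
$|Y_x'-Y_x|\lesssim b_x(Y_x+\max_{i\in S}\|We_i\|_p^p)$. By (\ref{e35}) these
events contribute $O(\beta\log n)\sum Y_x^{k_1}$ in total. The vectors $x$ on
the two new edges contribute $O(\beta)\sum Y_x^{k_1}$.

Young's inequality and $Y_x=Y_x^-+o(1)$ now give
$$
\E\sum Y_x'^{k_1}\le(1+0.6k_1r)\sum(Y_x^-)^{k_1}+
O\big(rn(n^{-\zeta/1000}U)^{k_1}\big).
$$
Since $U/U^-\ge(1+r)^{0.7}$, the lemma follows for large $k_1$.
\hfill$\Box$

\begin{lemma}
\label{l35}
$\E\Phi_4'\le\Phi_4^-$ up to a negligible error.
\end{lemma}

\noindent{\bf Proof:}\,
{\em The linear term.} We average (\ref{e26}). The diagonal blocks of $T$ give
$-\beta[P\Pi_uP]=-\beta\partial N$, up to $\tO(\beta n^{-1/2})$, and this
cancels $N-N^-$ up to $\tO(\beta^2)$. The off-diagonal blocks give
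$\tO(n^{-2+0.495})$. In $PTP_{SS}TP$, the terms that involve only one of the
two edges give $\beta[P\cS(P)P]$. The others give $\tO(\beta n^{\zeta-1/2})$,
even in absolute value, as in Lemma \ref{l32}. Together with that lemma and
(\ref{e310}) this shows that, entrywise,
$$
\E F'-F^-=\beta\big(W\cS(F)W+F\cS(N)W+N\cS(N)F+E_0\big)+O(rn^{-\gamma}\Psi),
$$
where $E_0=N\cS(N)N-[P\cS(P)P]$. We bound the four terms, starting with the
last.

An entry of $E_0$ is a sum over walks that cross an edge, return to it and
cross it again. The three pieces have lengths $\ell_1,\ell_2,\ell_3\le0.99$,
and the total length exceeds $0.99$. By symmetry let $\ell_1\le\ell_3$. By
Lemma \ref{l23}(a),(b), there are $\tO(1+n^{\ell_1+\ell_2-0.999})$ such walks
for given lengths, each of weight $O(n^{-(\ell_1+\ell_2+\ell_3)/2})$. So
$E_0=\tO(n^{-0.495})$, even with absolute values. Lemma \ref{l23}(b) also shows
that the row sums of $N^+\cS(N^+)$ are $\tO(n^{-0.009})$. Hence the entries of
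$N\cS(N)F$ are $O(n^{-\gamma}\Psi)$.

By (\ref{e35}), $\|\sigma\|_{2k/(k-2)}\lesssim n^\zeta\delta^{2/k}\le1$. Lemma
\ref{l31}(c), applied to each row, and H\"older's inequality give
$\|F\cS(N)W\|_k\lesssim\theta^{-1/2}\|F\|_k\le\nu\|F\|_k$.

Finally, the block of $Q^{-1/2}\cS(F)Q^{-1/2}$ on $g$ has norm at most
$(1.001+O(\theta))m_g$, where $m_g$ is the largest $|F_{xy}|$ with $x,y$ on
$g$. By Lemma \ref{l31}(c), row $x$ of $W\cS(F)W$ has $\ell^k$ norm at most
$$
(1.001+O(\theta))\Big(\rho\sum_g\|Q^{1/2}(Wx)_g\|^2m_g^2\Big)^{1/2}.
$$
The kernel is the one in the previous proof, so
$\|W\cS(F)W\|_k\le(1.02+O(\theta))\rho\|F\|_k$ for large $k$. By (\ref{e39})
and Young's inequality, the mean of the linear term of $\|F\|_k^k$ is at most
$$
(0.55kr+O(\beta\nu))\|F\|_k^k+O(rn^2(n^{-\gamma}\Psi)^k).
$$

{\em The remainder.} This is
$O(\sum_{x,y}(F_{xy}^{k-2}\Delta_{xy}^2+\Delta_{xy}^k))$, where $\Delta=F'-F$.
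Put $f_x=\sum_{i\in S}|(Fx)_i|$ and $f_S=\|F_{SS}\|$. Comparing (\ref{e38})
with (\ref{e26}) gives
$$
|\Delta_{xy}|\lesssim f_xb_y+b_xf_y+f_Sb_xb_y+E_{xy}.
$$
Here $E_{xy}$ is $\delta^2b_xb_y$ plus the absolute values of the terms of
length above $0.99$ in $NTN$ and in $NTN_{SS}TN$.

We have $E_{xy}\lesssim n^{-0.495}$, and we claim that
$\E E_{xy}^2\lesssim r\psi^2$. For $\delta^2b_xb_y$ this follows from
$\E b_x^2\lesssim r$. The diagonal blocks of $T$ in $NTN$ contribute
$\tO(\beta)\sum(u^w)^2$, summed over walks between the two given edges with
length between $0.99$ and $2$. This is $\tO(\beta n^{-0.99})$ by Lemma
\ref{l23}(a). The off-diagonal blocks contribute $\tO(n^{-2})$. The terms from
$NTN_{SS}TN$ have mean $\tO(\beta n^{-0.495})$, as shown above. This proves
the claim.

By Lemma \ref{l31}(d) and (\ref{e35}), the squares of the entries larger than
$\psi$ in a row of $|W|+N^+$ add up to
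$O(\min\{\theta^{-1},U\psi^{-\zeta}+\log n\})=O(\nu)$. Expand $f_x^2b_y^2$
according to the edges $g,h$. The terms that involve both edges have mean
$O(\beta^2\theta^{-2})=O(r\psi^2)$. So do the terms with one edge in which the
entry from $b_y$ is at most $\psi$, because the rows of $F$ have squared norm
$O(1/\theta)$. By Young's inequality, the other terms contribute
$O(\beta\nu)\|F\|_k^k$ to $\sum F_{xy}^{k-2}\E f_x^2b_y^2$.

Next, (\ref{e35}) and $\Psi\le\theta$ give $\sum_xb_x^3\lesssim1$ and
$\E b_x^3\lesssim\beta$. Moreover $\E f_S^k$ and $\E\sum_xf_x^k$ are
$O(\beta)\|F\|_k^k$, and
$$
F_{xy}^{k-2}f_S^2(b_xb_y)^2\le F_{xy}^k(b_xb_y)^{3/2}+f_S^k(b_xb_y)^{(k+6)/4}.
$$
So the terms with $f_S$, and the $k$th powers of $f_xb_y$, contribute
$O(\beta)\|F\|_k^k$. For $x$ on a new edge we have
$|F'_{xy}|\lesssim f_y+f_Sb_y+\psi$, and these entries add
$O(\beta\|F\|_k^k+n\psi^k)$.

As the entries of $F-F^-$ are $\tO(r)$, we conclude that
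$$
\E\|F'\|_k^k\le(1+0.6kr+C\beta\nu)\|F^-\|_k^k+O(rn^2(n^{-\gamma}\Psi)^k),
$$
with $C$ independent of $\zeta$ and $k_1$. Since $\Psi/\Psi^-=(1+r)^{0.7}$, the
factor $\Psi^{-k}$ absorbs $0.6kr$. For large $C_1$ the exponential factor
absorbs $C\beta\nu$. The last term is negligible for large $k$.
\hfill$\Box$

\begin{lemma}
\label{l36}
$\E\Phi_5'\le\Phi_5^-$ up to a negligible error.
\end{lemma}

\noindent{\bf Proof:}\,
Put $\eta_1=\eta+\delta\log n$. By Lemma \ref{l31}(b),
$\|\partial_eW_{SS}\|\lesssim\eta_1$. Since $\det L'=\det L\det(I-TW_{SS})$,
$$
n(\kappa_e'-\kappa_e)=\partial_e\tr(TW)+O(\|W_{SS}\|\eta_1)=O(\eta_1).
$$
By (\ref{e37}) the mean of the middle error term is $O(\Psi\eta_1)$. Dropping
the conditioning on admissibility changes the mean of $\partial_e\tr(TW)$ by
$O(n^{-1/2}\eta_1)+\tO(n^{-3/4})$, where the last term bounds the contribution
of $N_{gh}$ by Cauchy--Schwarz. Without the conditioning,
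$$
\frac1n\E\tr(TW)=-\beta\sum_{e'}\kappa_{e'}-\frac\beta2n^{-2-2\gamma}
\sum_cu_c\sum_{i,j}K_c(v,v')\,(W_{i\bar j}+W_{\bar ij}).
$$
The second term is present only in biased steps, and $v,v'$ are the vertices
of $i,\bar j$.

Apply $\partial_e$. The first term gives $-\beta\partial\kappa_e$. On the other
hand $\partial\kappa_e/\partial s=\partial_e\tr R/n=O(\eta_1)$. So Taylor's
formula and Lemma \ref{l31}(a) give
$$
\kappa_e-\kappa_e^-=\beta\partial\kappa_e+
O(\beta n^{-0.55}\eta_1+\beta^2n^{2\alpha}\theta^{-2}).
$$

In a biased step $\theta\gtrsim1/\log n$. Replacing $W$ by $N$ in the second
term therefore costs $\tO(\beta n^{-0.1}\eta)=O(\beta n^{-0.58})$. Consider a
walk $w$ counted by $K_c(v,v')$. The same walk contributes $u^w$ to
$N_{i\bar j}$, unless its length exceeds $0.99$, in which case
$u^w=O(n^{-0.495})$. These contributions add up to
$-\beta\partial_e\varphi(u)+O(\beta n^{-0.58})$. Any other walk $w'$ counted by
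$N_{i\bar j}$ or $N_{\bar ij}$ forms a pair as in Lemma \ref{l23}(c), either
with $w$ or with $w$ extended by $g$ and $h$. If $(c,w)$ comes from the list of
$\hat v\in\UU$, then
$|u^{w'}|\lesssim n^{0.9+0.495}(\hat v^w\hat u^{w'})^2$. So these walks
contribute $O(\beta n^{-0.6})$.

Let $Y=\kappa_e+\partial_e\Lambda$. The definition of $\Lambda_t$ cancels the
term $-\beta\partial_e\varphi$. The largest remaining error is
$\beta\Psi\eta\lesssim rn^{2\alpha-0.578}$. Hence
$$
|\E Y'-Y^-|\lesssim rn^{-0.577},\qquad
(Y'-Y)^2\lesssim\beta^2\eta_1^2\lesssim rn^{-1.2},\qquad |Y-Y^-|\lesssim r .
$$
By Young's inequality $\E Y'^k\le(1+r)(Y^-)^k+O(rn^{-0.577k})$. Since
$\theta(1+r)=\theta^-$, the lemma follows. \hfill$\Box$

\subsection{The proof of Theorem \ref{t12}}

After the first stage the graph is good at time $0$ and $\Phi=o(1)$, as there
are no grid points. In each step of the second stage the algorithm tries all
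$O(n^2)$ admissible switchings and applies one that minimizes the new value of
$\Phi$.

Suppose the graph is good before the step. Then after it there is no short
cycle and $H\succ0$ at all grid points. Distinct grid points have distinct
predecessors, and deep predecessors have negligible potentials. So by Lemmas
\ref{l22}, \ref{l24} and \ref{l33}--\ref{l36}, the random step raises $\Phi$ by
$O(n^{-1-\zeta/2})$ in expectation, and the chosen step does no worse. There
are $O(n)$ steps, so $\Phi$ stays $o(1)$ and the graph remains good.

Every target $u^*=u^*(a)$ is a grid point at time $t_1$. Multiplying $H\succ0$
by $2z$ and using (\ref{e21}), (\ref{e22}) and (\ref{e33}), we get on
$\one^\perp$
$$
A(a)\prec f_a(z)-2zs\le\lambda_*(a)+O(n^{-0.56})-\Omega(n^{-0.552}/\log n).
$$
Both $A(a)$ and $\lambda_*(a)$ are Lipschitz in $a$. Therefore
$A(a)\preceq\lambda_*(a)-n^{-0.56}$ on $\one^\perp$ for every
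$\epsilon$-weighting. Applying this to $-a$ bounds the smallest eigenvalue.

It remains to check the running time. There are polynomially many targets,
grid points, words with $O(\log n)$ letters, and cores of bounded rank with
$O(\log n)$ edges. The sum over the labelings of a core is computed by dynamic
programming along its $O(1)$ paths. Lengths are compared exactly, as the
vectors in $\UU$ are rational. All matrices that we invert have inverses of
norm $O(n)$. Hence $\Phi$ can be evaluated to within $n^{-3}$ in polynomial
time, and this accuracy suffices in both stages. This proves Theorem
\ref{t12}, and with it Theorem \ref{t11}. \hfill$\Box$

\section{Concluding remarks}

\begin{itemize}
\item
The exponent $0.56$ has not been optimized. The exponent in the running time
depends on $d$ and $\epsilon$.
\item
It is natural to ask for an analog of Theorem \ref{t12} for polynomials in the
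permutations with matrix coefficients, which would remove the error term from
the norm bounds in \cite{BC} and \cite{OW}. Our bias uses the fact that real
weights commute, and we do not know a substitute for it in that setting.
\item
The construction is not strongly explicit: it does not produce the neighbors
of a given vertex in time polylogarithmic in $n$. We do not settle the problem
in \cite{Al} of finding strongly explicit Ramanujan graphs of every degree and
size.
\end{itemize}

\end{document}
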